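# Rational dilation holds on no smoothly bounded domain except the disc and the annulus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that rational dilation fails on every compact subset of $\mathbb C^n$, $n\ge3$, with nonempty interior. It also fails on every compact planar set whose interior has a component with two or more holes. Neither result assumes any boundary regularity. We then solve the rational dilation problem for bounded domains with $C^2$ boundary in all dimensions: it holds exactly for planar domains with at most one hole. In contrast, we give infinitely many inequivalent nonsmooth domains in $\mathbb C^2$ on which it holds.

## 1. Introduction

Let $X\subset\mathbb C^n$ be compact. Write $\mathrm{Rat}(X)$ for the rational functions whose denominators have no zeros on $X$, and $R(X)$ for its uniform closure. The set $X$ is a *spectral set* for a commuting tuple $T$ of Hilbert space operators if it contains the joint spectrum of $T$ and $\|f(T)\|\le\|f\|_X$ for all $f\in \mathrm{Rat}(X)$. It is a *complete spectral set* if the same inequality holds for matrices over $\mathrm{Rat}(X)$. By Arveson's theorem [5], this is equivalent to $T$ having a normal dilation on the Shilov boundary.

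*Rational dilation holds on $X$* if $X$ is a complete spectral set whenever it is a spectral set. The rational dilation problem asks for which closures of bounded domains this is true.

### Previous results

Rational dilation holds on the disc (Sz.-Nagy [18]), the annulus (Agler [1]), the bidisc (Andô [4]) and the symmetrized bidisc (Agler–Young [3]).

In the plane, Agler, Harland and Raphael [2] found a counterexample on a domain with two holes. Dritschel and McCullough [9] proved failure on all domains with exactly two holes and analytic boundary. Pickering [16] treated finitely many holes under a symmetry assumption.

In several variables, it fails on the tridisc (Parrott [14]) and on the unit ball of every norm on $\mathbb C^n$, $n\ge3$ (Paulsen [15], Pisier [17, Corollary 3.9]). Other domains have been studied one at a time. Pal [11] proposed a counterexample on the tetrablock, but Ball and Sau [6] showed that the condition it violates is not necessary for dilation. Failure on the tetrablock was proved in 2026 by Mandal and Ray [10], and then on the pentablock and hexablock by Pal and Tomar [13]. As noted in [12], no domain of dimension above two was known to admit rational dilation.

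### New results

**Theorem A.** *Let $X\subset\mathbb C^n$ be compact with nonempty interior, $n\ge3$. There are commuting $6\times6$ matrices $T=(T_1,\dots,T_n)$ for which $X$ is a spectral set but not a complete spectral set. With larger matrices, the contractive homomorphism $f\mapsto f(T)$ can be given completely bounded norm at least $\frac12\sqrt{n+2}$.*

This covers the tetrablock, pentablock, hexablock and all symmetrized polydiscs of dimension at least three.

A *hole* of a bounded planar domain is a bounded component of its complement.

**Theorem B.** *Let $X\subset\mathbb C$ be compact. Suppose a component of its interior has at least two holes, possibly infinitely many. Then $X$ is a spectral set for some matrix $T$ of size at most $9$ such that $\|\Phi(T)\|>\|\Phi\|_X$ for some $2\times2$ matrix $\Phi$ over $\mathrm{Rat}(X)$.*

**Theorem C.** *Let $\Omega\subset\mathbb C^n$ be a bounded domain with $C^2$ boundary. Rational dilation holds on $\overline\Omega$ if and only if $n=1$ and $\Omega$ is conformally a disc or an annulus.*

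Dimension two is exceptional. For a closed set $I\subset\mathbb T$ contained in no closed semicircle, put
$$K_I=\{\beta\in\mathbb C:\operatorname{Re}(\omega\beta)\le1\ \text{ for all }\omega\in I\},\qquad X_I=\{(\beta+\bar\beta p,\ p):\beta\in K_I,\ |p|\le1\}.$$
The set $K_I$ is compact and convex. The set $X_I$ is the closure of the domain given by $\beta\in\operatorname{int}K_I$, $|p|<1$. For $I=\mathbb T$ it is the closed symmetrized bidisc.

**Theorem D.** *Rational dilation holds on every $X_I$. For finite sets $I$ of different cardinalities, the algebras $R(X_I)$ are not isomorphic to each other, or to the algebras of the bidisc and the symmetrized bidisc.*

We do not classify nonsmooth domains in $\mathbb C^2$, or irregular planar sets whose interior components all have at most one hole.

### Sources of the methods

Theorem A uses Parrott's matrices. The use of John's ellipsoid with fermionic operators comes from operator space theory [15, 17]. Here we apply John's argument directly to holomorphic maps, so nothing about $X$ has to be computed.

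Theorem B uses $2\times2$ inner functions as obstructions, as in [2, 9]. Its new ingredients are a matrix coupling two Ahlfors extremal problems and an estimate for Garabedian kernels that is independent of the connectivity.

Theorem C uses Pinchuk's scaling method. Theorem D uses the functions of Agler and Young [3] and the fundamental operator of Bhattacharyya, Pal and Shyam Roy [8].

## 2. Preliminaries

Fix a component $U$ of the interior of $X$. Let $\mathcal B_{p,q}$ be the set of locally uniform limits on $U$ of $p\times q$ matrices over $\mathrm{Rat}(X)$ of norm at most $1$ on $X$. It is compact by Montel's theorem. The class $\mathcal B=\mathcal B_{1,1}$ is preserved by composition with automorphisms of the disc $\mathbb D$.

Let $T$ be a tuple of commuting matrices with joint spectrum in $U$. Then $X$ is a spectral set for $T$ exactly when $\|f(T)\|\le1$ for all $f\in\mathcal B$. If $\|\Phi(T)\|>1$ for some $\Phi\in\mathcal B_{p,q}$, then the same holds for a rational $\Phi$ with $\|\Phi\|_X\le1$.

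We use the elementary equivalence
$$\left\|\begin{pmatrix}\alpha I&B\\0&\alpha I\end{pmatrix}\right\|\le1\iff\|B\|\le1-|\alpha|^2,\tag{1}$$
which also holds with both inequalities strict.

Given $a\in U$ and matrices $B_1,\dots,B_n$ of the same shape, the *Parrott tuple* $T_j=\begin{pmatrix}a_jI&B_j\\0&a_jI\end{pmatrix}$ is commuting, and
$$f(T)=\begin{pmatrix}f(a)I&B(f)\\0&f(a)I\end{pmatrix},\qquad B(f)=\sum_j\partial_jf(a)B_j .$$
By (1) and composition with disc automorphisms,
$$X\text{ is a spectral set for }T\iff\|B(f)\|\le1\text{ for all }f\in\mathcal B\text{ with }f(a)=0.\tag{2}$$

## 3. Proof of Theorem A

Fix $a\in U$ and $3\le m\le n$. Write $Df=(\partial_1f(a),\dots,\partial_mf(a))$.

Among all $F=(f_1,\dots,f_m)^t\in\mathcal B_{m,1}$ with $F(a)=0$, choose one maximizing $|\det DF|$. The maximum exists by compactness. It is positive, as a small multiple of $(z_j-a_j)_{j\le m}$ shows. Define the row vector $v(f)\in\mathbb C^m$ by $Df=v(f)\,DF$, so that $v(f_j)=e_j$.

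**Lemma 1.** *If $f\in\mathcal B$ and $f(a)=0$, then $|v(f)|^2\le m$.*

*Proof.* For $0<t<1$ put
$$G=\begin{pmatrix}\sqrt{1-t}\,F\\ \sqrt t\,f\end{pmatrix}\in\mathcal B_{m+1,1},\qquad M=\begin{pmatrix}\sqrt{1-t}\,I_m\\ \sqrt t\,v(f)\end{pmatrix}.$$
Then $DG=M\,DF$. Choose a contraction $W:\mathbb C^{m+1}\to\mathbb C^m$ that is isometric on the range of $M$. The map $WG$ competes with $F$, so
$$1\ge|\det WM|^2=\det M^*M=(1-t)^{m-1}\bigl(1-t+t|v(f)|^2\bigr).$$
The right side equals $1$ at $t=0$, and its derivative there is $|v(f)|^2-m$. ∎

Let $k=\lfloor m/2\rfloor$. Let $C(v):\Lambda^k\mathbb C^m\to\Lambda^{k+1}\mathbb C^m$ be exterior multiplication by $v$, and put $C_j=C(e_j)$. Since $\|C(v)\|\le|v|$, Lemma 1 and (2) show that $X$ is a spectral set for the Parrott tuple $T$ with
$$B(f)=m^{-1/2}\,C(v(f)).$$
The same bound on $C(v)$ shows that $\Phi=\sum_jf_jC_j$ belongs to the appropriate class $\mathcal B_{p,q}$. The only nonzero block of $\Phi(T)$ is $m^{-1/2}\sum_jC_j\otimes C_j$.

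Put $\xi_k=\sum_{|J|=k}e_J\otimes e_J$, where the $e_J$ form the standard orthonormal basis of $\Lambda^k\mathbb C^m$. The signs in the two tensor factors cancel, so
$$\Bigl(\sum_jC_j\otimes C_j\Bigr)\xi_k=(k+1)\,\xi_{k+1}.$$
Since $\|\xi_k\|^2=\binom mk$,
$$\|\Phi(T)\|^2\ge\frac{(k+1)^2\binom m{k+1}}{m\binom mk}=\frac{(k+1)(m-k)}m\ge\frac{m+2}4>1 .$$
For $m=3$ the matrices $T_j$ have size $6$. Taking $m=n$ gives the last assertion. ∎

## 4. Proof of Theorem B

Let $X\subset\mathbb C$ be compact and let $U$ be a component of its interior. We prove that $U$ has at most one hole under the following hypothesis.

**(H)** *If $X$ is a spectral set for a matrix $T$ of size at most $9$ with spectrum in $U$, then $\|\Phi(T)\|\le1$ for all $\Phi\in\mathcal B_{2,2}$.*

The plan is to show that (H) forces the Ahlfors function of $X$ to map $U$ properly onto $\mathbb D$ with degree at most two.

### 4.1. Szegő kernels and Ahlfors functions

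Let $\Omega$ be a bounded domain whose boundary consists of finitely many disjoint real-analytic Jordan curves, with positively oriented unit tangent $\tau$. Let $S_w=S(\cdot,w)$ be the Szegő kernel of the Hardy space $H^2(\partial\Omega,ds)$, and let $L_w=L(\cdot,w)$ be the Garabedian kernel. We use the following classical facts [7].

* The functions $S_w$ and $L_w-\frac1{2\pi(z-w)}$ are holomorphic near $\overline\Omega$.
* $L(z,w)=-L(w,z)$, and $L_w$ has no zeros on $\overline\Omega$.
* On $\partial\Omega$,
$$\overline{S_w}=-i\tau L_w,\qquad\overline{L_w}=-i\tau S_w.\tag{3}$$

Thus the Ahlfors function $\varphi_w=S_w/L_w$ is holomorphic near $\overline\Omega$ and unimodular on $\partial\Omega$. It satisfies $\varphi_w(w)=0$ and $\varphi_w'(w)=\gamma(w):=2\pi S(w,w)$.

Suppose $f$ is holomorphic near $\overline\Omega$, with $|f|\le1$ on $\Omega$ and $f(w)=0$. Then $fL_w\in H^2$, and the reproducing property and (3) give
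$$\|fL_w-S_w\|^2\le\bigl(\gamma(w)-\operatorname{Re}f'(w)\bigr)/\pi .$$
In particular $|f'(w)|\le\gamma(w)$. Evaluating at $z$ and multiplying by $|\varphi_w(z)|^2\le1$, we get
$$|S_w(z)|^2\,|f(z)-\varphi_w(z)|^2\le S(z,z)\bigl(\gamma(w)-\operatorname{Re}f'(w)\bigr)/\pi.\tag{4}$$

Now choose open neighbourhoods of $X$ shrinking to $X$, each a finite union of such domains with disjoint closures. Let $\Omega_j$ be the component of the $j$th neighbourhood that contains $U$. A superscript $j$ marks its kernels and Ahlfors functions.

A holomorphic contractive matrix function on $\Omega_j$ can be extended by zero to the other components. By Runge's theorem, its restriction to $U$ therefore lies in $\mathcal B_{p,q}$. Conversely, a rational function with $\|f\|_X<1$ is holomorphic and bounded by $1$ near $\overline{\Omega_j}$ for large $j$.

By the Schwarz lemma, $2\pi S^j(w,w)\le1/\operatorname{dist}(w,\partial U)$. After passing to a subsequence, $S^j$ converges locally uniformly on $U\times U$. **From now on $S$ denotes this limit**, and $\gamma(w)=2\pi S(w,w)$. Let $\varphi_w\in\mathcal B$ be a cluster point of $\varphi^j_w$.

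Passing to the limit, (4) and $|f'(w)|\le\gamma(w)$ hold for every $f\in\mathcal B$ with $f(w)=0$. In particular $\gamma(w)>0$, so $S_w$ has isolated zeros. The maximum principle now gives, for each compact $Y\subset U$,
$$\sup_Y|f-\varphi_w|^2\le C_{Y,w}\bigl(\gamma(w)-\operatorname{Re}f'(w)\bigr)\qquad(f\in\mathcal B,\ f(w)=0).\tag{5}$$
Hence the cluster point is unique, and $\varphi_w^j\to\varphi_w$. Passing to the limit also shows that
$$\bigl(1-f(z)\overline{f(w)}\bigr)S(z,w)\ \text{ is a positive semidefinite kernel for every }f\in\mathcal B.\tag{6}$$

For $f$ holomorphic on $U$, put
$$\delta_wf=\frac{f'(w)}{\gamma(w)},\qquad J_w(f)=\begin{pmatrix}f(w)&\delta_wf\\0&f(w)\end{pmatrix}.$$
For $f\in\mathcal B$ with values in $\mathbb D$, put $t_w(f)=|\delta_wf|/(1-|f(w)|^2)$. This number is at most $1$ and is unchanged when $f$ is composed with a disc automorphism. By (5), $t_w(f)=1$ exactly when $f$ is a disc automorphism composed with $\varphi_w$. By (1), $t_w(f)<1$ implies $\|J_w(f)\|<1$.

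### 4.2. A uniform estimate and a family of test functions

Fix an open disc $\Delta$ with $\overline\Delta\subset U$.

**Lemma 2.** *For $b,c\in\Delta$, we have $\sup_j\max_{\partial\Omega_j}|L^j_c/L^j_b|<\infty$.*

*Proof.* In this proof we work on $\Omega=\Omega_j$ and omit $j$. Let $N$ be the number of boundary curves. For $\zeta\in\Omega\setminus\overline\Delta$ and $|\mu|=1$, put
$$s_\zeta=\mu L_\zeta+\bar\mu S_\zeta=\mu L_\zeta\,(1+\bar\mu^2\varphi_\zeta).$$
This function has a simple pole at $\zeta$ and no zeros in $\Omega$. Any two closed semicircles meet, so we can choose $\mu=\mu(\zeta)$ with $\operatorname{Re}(\bar\mu^2\varphi_\zeta)\ge0$ at both $b$ and $c$. Then
$$|L_\zeta|\le|s_\zeta|\le2|L_\zeta|\quad\text{at }b\text{ and at }c.\tag{7}$$

Take distinct $\zeta,\zeta'\in\Omega\setminus\overline\Delta$ and $t>0$, and put $s=s_\zeta-ts_{\zeta'}$. By (3), $-i\tau s^2=|s|^2$ on $\partial\Omega$. Let $Z$ and $Z_\partial$ count the zeros of $s$ in $\Omega$ and on $\partial\Omega$, with multiplicity. The total winding number of $\tau$ is $2-N$. The argument principle for $s^2$, with boundary zeros given half weight, yields
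$$2Z-4+Z_\partial=N-2 .$$
The function $s$ vanishes somewhere on each boundary curve. Otherwise $s^2$ would have even winding number on that curve, whereas $\tau$ has winding number $\pm1$. So $Z_\partial\ge N$, and hence $Z\le1$.

It follows that $R=s_\zeta/s_{\zeta'}$ is holomorphic and zero-free on $\Delta$, and takes each positive value at most once there. One of the two square roots of $R/|R(b)|$ therefore omits both $0$ and $1$. By Schottky's theorem, $|R(c)|\le C|R(b)|$, where $C$ depends only on $\Delta,b,c$. By (7) and the antisymmetry of $L$,
$$|L_c/L_b|(\zeta)\le4C\,|L_c/L_b|(\zeta').$$
Letting $\zeta$ and $\zeta'$ tend to the boundary gives
$$\max_{\partial\Omega}\left|\frac{L_c}{L_b}\right|\le4C\min_{\partial\Omega}\left|\frac{L_c}{L_b}\right|\le4C\frac{\|L_c\|_{L^2(ds)}}{\|L_b\|_{L^2(ds)}}=4C\sqrt{\frac{S^j(c,c)}{S^j(b,b)}} .$$
The last expression has a finite limit as $j\to\infty$. ∎

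Fix $a\in\Delta$ for the rest of the section, and put
$$\varphi=\varphi_a,\qquad K(z,w)=K_w(z)=\bigl(1-\varphi(z)\overline{\varphi(w)}\bigr)S(z,w).$$

**Lemma 3.** *Let $b,c\in\Delta$ and $\psi=\varphi_b$. There are holomorphic functions $h,k$ on $U$ and a constant $M$ such that $hS_b=\psi K_c$ and, for all $\eta>0$,*
$$\Phi_\eta:=\frac1{\sqrt{1+\eta^2M^2}}\begin{pmatrix}\varphi&\eta h\\-\eta k&\psi\end{pmatrix}\in\mathcal B_{2,2}.$$

*Proof.* Write $\varphi^j=\varphi_a^j$ and $\psi^j=\varphi_b^j$, and put
$$h^j=\bigl(1-\overline{\varphi^j(c)}\varphi^j\bigr)\frac{S^j_c}{L^j_b},\qquad k^j=\bigl(\varphi^j-\varphi^j(c)\bigr)\frac{L^j_c}{L^j_b}.$$
Both functions are holomorphic near $\overline{\Omega_j}$. By (3), $h^j=\varphi^j\psi^j\overline{k^j}$ on $\partial\Omega_j$. By Lemma 2, both are bounded by a constant $M$ independent of $j$.

On $\partial\Omega_j$, the columns of $\begin{pmatrix}\varphi^j&\eta h^j\\-\eta k^j&\psi^j\end{pmatrix}$ are therefore orthogonal and have length at most $\sqrt{1+\eta^2M^2}$. Apply the maximum principle, and pass to a subsequence along which $h^j$ and $k^j$ converge on $U$. ∎

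### 4.3. Coupling two extremal problems

**Proposition 4.** *Assume (H). In Lemma 3, suppose that $t_b(\varphi)<1$. Then $h\in\mathcal W:=\operatorname{span}\{1,\varphi,\psi,\varphi\psi\}$.*

*Proof.* The functions $\varphi$ and $\psi$ are not related by a disc automorphism. So $a\ne b$ and $t_a(\psi)<1$. Suppose that $h\notin\mathcal W$.

*Step 1: the matrix.* Choose $r\le5$ points $z_1,\dots,z_r\in U\setminus\{a,b\}$ whose evaluations form a basis for the dual of $\mathcal W+\mathbb Ch$. Choose constants $c_i$ so that
$$\lambda(f)=\delta_af+\sum_ic_if(z_i)$$
vanishes on $\mathcal W$ and satisfies $\lambda(h)=1$. For $0<\varepsilon<1$, define $E:\mathcal O(U)\to\mathbb C^2\oplus\mathbb C^r\oplus\mathbb C^2$ by
$$Ef=\Bigl(\varepsilon^2\lambda(f),\ \varepsilon^2\lambda(\varphi f)\ ;\ \ \varepsilon\bigl[f(z_i)-f(b)-(\delta_bf)\psi(z_i)\bigr]_{i=1}^r\ ;\ \ \delta_bf,\ f(b)\Bigr).$$

If the last block of $Ef$ vanishes, the middle block is $\varepsilon[f(z_i)]$. If both vanish, the first block is $\varepsilon^2(\delta_af,f(a))$. Thus $E$ is onto, and its kernel is the ideal of functions that vanish at every $z_i$ and vanish doubly at $a$ and $b$.

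Define $T=T_\varepsilon$ by $TEf=E(zf)$. This matrix has size at most $9$ and spectrum in $U$, and $g(T)Ef=E(gf)$ for $g\in\mathcal O(U)$. Consequently
$$g(T)=\begin{pmatrix}J_a(g)&\varepsilon A_1(g)&\varepsilon^2A_2(g)\\0&\operatorname{diag}g(z_i)&\varepsilon A_3(g)\\0&0&J_b(g)\end{pmatrix}.\tag{8}$$
Here the $A_l(g)$ are independent of $\varepsilon$, and depend linearly on $g(a),g'(a),g(b),g'(b)$ and the $g(z_i)$.

Let $y_1,x_1$ be the standard basis vectors of the first block, in that order. Let $y_2,x_2$ be those of the last block. Since $\lambda$ annihilates $\mathcal W$, we have $E1=x_2$ and $E\psi=y_2$. Also, the first coordinate of $E(\varphi f)$ is the second coordinate of $Ef$. Hence
$$\varphi(T)^*y_1=x_1,\qquad\psi(T)x_2=y_2,\qquad\langle h(T)x_2,y_1\rangle=\varepsilon^2.\tag{9}$$

*Step 2: $X$ is a spectral set for $T_\varepsilon$ when $\varepsilon$ is small.* If not, there are a sequence $\varepsilon\to0$ and nonconstant $f_\varepsilon\in\mathcal B$ with $\|f_\varepsilon(T_\varepsilon)\|>1$. By von Neumann's inequality, this property survives composition of $f_\varepsilon$ with any disc automorphism.

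We may thus assume that $f_\varepsilon(a)=0$ and $f_\varepsilon\to f\in\mathcal B$. Then $|f|<1$ on $U$. By (8), the matrix $J_a(f)\oplus\operatorname{diag}f(z_i)\oplus J_b(f)$ has norm at least $1$. So $t_a(f)=1$ or $t_b(f)=1$.

Suppose $t_a(f)=1$. After rotations, $t=\delta_af_\varepsilon$ lies in $[0,1]$ and tends to $1$. By (5), $f_\varepsilon\to\varphi$. By (8), $f_\varepsilon(T)x_1=ty_1$. So, as a map $\mathbb Cx_1\oplus x_1^\perp\to\mathbb Cy_1\oplus y_1^\perp$,
$$f_\varepsilon(T)=\begin{pmatrix}t&\beta\\0&D\end{pmatrix}.$$
The block $D$ tends to $0\oplus\operatorname{diag}\varphi(z_i)\oplus J_b(\varphi)$. Since $t_b(\varphi)<1$, there is a fixed $\rho<1$ with $\|D\|\le\rho$ for small $\varepsilon$.

By the first identity in (9), the row $\beta$ is also the corresponding block of $(f_\varepsilon-\varphi)(T)$. Its entry at $y_1$ is zero. Its other entries lie in the off-diagonal blocks of (8). By (5) and Cauchy's estimates,
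$$\|\beta\|^2\le C\varepsilon^2(1-t)\le(1-t^2)(1-\rho^2)$$
for small $\varepsilon$. By the Cauchy–Schwarz inequality, for $\xi\in\mathbb C$ and $v\perp x_1$,
$$|t\xi+\beta v|^2+\|Dv\|^2\le|\xi|^2+(1-\rho^2)\|v\|^2+\rho^2\|v\|^2 .$$
So $f_\varepsilon(T)$ is a contraction, which is a contradiction.

Suppose instead that $t_b(f)=1$. Renormalize so that $f_\varepsilon(b)=0$ and $t=\delta_bf_\varepsilon\ge0$. Then $t\to1$, $f_\varepsilon\to\psi$, and $f_\varepsilon(T)^*y_2=tx_2$. The same argument applies to $f_\varepsilon(T)^*$, with $(y_2,x_2)$ in place of $(x_1,y_1)$. It now uses $\psi(T)x_2=y_2$ and $t_a(\psi)<1$.

*Step 3: the matrix inequality fails.* Fix a small $\varepsilon$. By (8), $\langle k(T)x_1,y_2\rangle=0$. Pairing $\Phi_\eta(T)(x_1\oplus x_2)$ with $y_1\oplus y_2$ and using (9), we get
$$\|\Phi_\eta(T)\|\ge\frac{2+\eta\varepsilon^2}{2\sqrt{1+\eta^2M^2}}.$$
This exceeds $1$ for small $\eta>0$, contradicting (H). ∎

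### 4.4. The Ahlfors function has degree at most two

**Lemma 5.** *Under (H), the kernel $K$ has rank at most $2$.*

*Proof.* By (6), $K$ is the reproducing kernel of a Hilbert space of holomorphic functions on $U$. By the identity theorem, $\mathcal M=\operatorname{span}\{K_c:c\in\Delta\}$ is dense in that space. It suffices to show that $\dim\mathcal M\le2$.

If $t_b(\varphi)=1$ for every $b\in\Delta$, then $2\pi K(b,b)=|\varphi'(b)|>0$ on $\Delta$. Polarization gives $2\pi K(z,w)=\sqrt{\varphi'(z)}\,\overline{\sqrt{\varphi'(w)}}$ on $\Delta\times\Delta$. So $\dim\mathcal M=1$.

Otherwise $t_b(\varphi)<1$ for all $b$ in a nonempty open subset of $\Delta$. For each such $b$, Lemma 3 and Proposition 4 give $\mathcal M\subset(S_b/\psi)\,\mathcal W$, where $\psi=\varphi_b$. The function $S_b/\psi$ has a simple pole at $b$, while the elements of $\mathcal M$ are holomorphic. Therefore
$$\mathcal M\subset\operatorname{span}\{(\varphi-\varphi(b))S_b/\psi,\ \ S_b,\ \ \varphi S_b\}.$$
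If $\dim\mathcal M\ge3$, equality holds. The three-dimensional space $\mathcal M$ then contains $S_b$ for infinitely many $b$.

But by (6), multiplication by $z$ is bounded on the Hilbert space with kernel $S$. The $S_b$ are nonzero eigenvectors of its adjoint with distinct eigenvalues, so they are linearly independent. This is a contradiction. ∎

We can now write
$$S(z,w)=\frac{e(z)e(w)^*}{1-\varphi(z)\overline{\varphi(w)}},$$
where each $e(z)$ is a nonzero row vector of length $d\le2$.

We use the tangential Nevanlinna–Pick theorem, a standard consequence of commutant lifting [19]. It concerns any family of points $\lambda_i\in\mathbb D$ and rows $u_i,v_i\in\mathbb C^d$. If the kernel $(u_iu_j^*-v_iv_j^*)/(1-\lambda_i\bar\lambda_j)$ is positive semidefinite, then there is a holomorphic $A:\mathbb D\to M_d$ with $\|A\|\le1$ and $u_iA(\lambda_i)=v_i$.

By (6), each $f\in\mathcal B$ therefore has such a function $A_f$ with $e(z)A_f(\varphi(z))=f(z)e(z)$. In particular,
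$$\det\bigl(f(z)I-A_f(\varphi(z))\bigr)=0\qquad(z\in U).\tag{10}$$

Take $f$ to be a small multiple of $z$. Then (10) shows that the local inverse of $\varphi$ at $a$ satisfies a monic equation of degree $d$ whose coefficients are holomorphic on $\mathbb D$. Let $\Sigma$ be the connected Riemann surface of this algebraic function. It carries a proper holomorphic map $\pi:\Sigma\to\mathbb D$ of degree at most $d$, and a nonconstant holomorphic function $\zeta:\Sigma\to\mathbb C$. On some nonempty open set, $\zeta$ takes values in $U$ and $\varphi\circ\zeta=\pi$.

Let $f\in\mathrm{Rat}(X)$ with $\|f\|_X\le1$. By (10), the meromorphic function $\det\bigl((f\circ\zeta)I-A_f\circ\pi\bigr)$ vanishes on an open set, and hence on all of $\Sigma$. Since $\|A_f\|\le1$, it follows that $|f\circ\zeta|\le1$ on $\Sigma$. Applying this to $f(z)=\operatorname{dist}(\xi,X)/(z-\xi)$ for each $\xi\notin X$, we find that $\zeta(\Sigma)\subset X$.

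The set $\zeta(\Sigma)$ is open, is connected and meets $U$. So it lies in $U$, and $\varphi\circ\zeta=\pi$ on all of $\Sigma$. Since $\pi$ is proper, $\zeta:\Sigma\to U$ is proper and hence onto. Consequently $\varphi:U\to\mathbb D$ is proper of degree at most $2$.

Choose radii $r\uparrow1$ such that the circles $r\mathbb T$ contain no critical values of $\varphi$. Each $\varphi^{-1}(r\mathbb T)$ consists of at most two Jordan curves. So the component of $\varphi^{-1}(r\mathbb D)$ containing $a$ has at most one hole, and these components increase to $U$.

If $U$ had two holes, it would contain two cycles with linearly independent vectors of winding numbers about two points outside $U$. Both cycles would lie in one of these components, which is impossible. Thus $U$ has at most one hole, and Theorem B is proved. ∎

## 5. Proof of Theorem C

The case $n\ge3$ follows from Theorem A.

Let $n=1$. If $\Omega$ has at least two holes, apply Theorem B. Otherwise a conformal map onto a disc or an annulus extends to a homeomorphism of the closures. By Mergelyan's theorem, composition with this map identifies the two rational algebras completely isometrically. Rational dilation then follows from [18] and [1].

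Let $n=2$ and $X=\overline\Omega$. Take a point of $X$ farthest from the origin. In suitable complex affine coordinates $(z,w)$ centred at that point,
$$X\subset\{\operatorname{Re}w\ge c|z|^2\}\quad\text{for some }c>0.$$
Near $0$, the set $X$ is given by $\operatorname{Re}w\ge g(z,\operatorname{Im}w)$, where $g$ is $C^2$, $g(0)=0$ and $dg(0)=0$. The quadratic Taylor polynomial $Q$ of $g(z,0)$ is positive definite. After rescaling $z$ and changing $c$, we may write $Q(z)=|z|^2+\operatorname{Re}(\beta z^2)$.

It suffices to prove failure on one of the linear images
$$X_\delta=\{(z,w):(\sqrt\delta\,z,\delta w)\in X\}\subset\{\operatorname{Re}w\ge c|z|^2\}.$$
On any bounded set, $X_\delta$ is given by $\operatorname{Re}w\ge Q(z)+o(1)$, uniformly as $\delta\to0$.

Put $u=w-\beta z^2$ and $\chi(z,w)=(2z,\ 1-u)/(1+u)$. Then
$$1-|\chi|^2=\frac{4\,(\operatorname{Re}w-Q(z))}{|1+u|^2}.\tag{11}$$
The map $\chi$ is a biholomorphism from $\{\operatorname{Re}w>Q(z)\}$ onto the unit ball $\mathbb B$, and it sends $a=(0,1)$ to $0$.

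For $0<\theta<1$, let $T$ be the $3\times3$ Parrott pair at $a$ for which $B(f)$ is the row $\theta\,\nabla(f\circ\chi^{-1})(0)$. For small $\delta$ we have $\chi^{-1}(\theta\overline{\mathbb B})\subset X_\delta$. By the Schwarz lemma and (2), $X_\delta$ is then a spectral set for $T$.

The function $\chi$ may have poles on $X_\delta$, so we modify it. Put
$$y=\sqrt\theta\,z\,(1+w)^{-\sigma},\qquad G(z,w)=\chi(y,w).$$
On $\operatorname{Re}w\ge0$, the factor $(1+w)^{-\sigma}$ has modulus at most $1$ and argument at most $\sigma\pi/2$ in absolute value. We can therefore choose $0<\sigma<1-\theta$ so that $Q(y)\le Q(z)$ there.

On $X_\delta$ we have $|y|^2\le|w|\,|1+w|^{-2\sigma}/c$. Hence $G\to(0,-1)$ as $|w|\to\infty$, uniformly in $\delta$. On the part of $X_\delta$ where $|w|$ is at most a fixed constant, $\operatorname{Re}w\ge Q(y)-o(1)$. These two facts and (11) show that the denominator of $G$ has no zeros on $X_\delta$ for small $\delta$, and that
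$$\limsup_{\delta\to0}\|G\|_{X_\delta}\le1 .$$
The entries of $G$ lie in $R(X_\delta)$, because $(1+w)^{-\sigma}$ is a uniform limit of polynomials on $X_\delta$.

Regard $G$ as a $1\times2$ matrix. As $\theta\to1$, we have $G\to\chi$ near $a$. So the first row of $G(T)$ tends to $(0,1,0,0,0,1)$, which has norm $\sqrt2$. Fix $\theta$ with $\|G(T)\|>1$. For small $\delta$, the set $X_\delta$ is a spectral set for $T$ but not a complete spectral set. ∎

## 6. Proof of Theorem D

Write $X=X_I$ and $K=K_I$. Let $(S,P)$ be a commuting pair of operators with
$$\|f(S,P)\|\le\|f\|_X\quad\text{for all scalar polynomials }f.\tag{12}$$

**Step 1: an operator inequality.** We claim that
$$\operatorname{Re}\bigl(\omega(S-S^*P)\bigr)\le 1-P^*P\qquad(\omega\in I).\tag{13}$$
Put $q=2-\omega s$ and $m=2\omega p-s$. Expanding,
$$q(S,P)^*q(S,P)-m(S,P)^*m(S,P)=4(1-P^*P)-4\operatorname{Re}\bigl(\omega(S-S^*P)\bigr).\tag{14}$$
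At a point $(\beta+\bar\beta p,p)\in X$ this reads $|q|^2-|m|^2=4(1-|p|^2)(1-\operatorname{Re}\omega\beta)\ge0$.

With $b=\omega\beta$, we have $q=(2-b)-\bar b\omega^2p$. Here $|b|\le|2-b|$, $\operatorname{Re}(2-b)\ge1$, and $b$ is bounded. So $q(X)$ lies in a bounded closed sector $|\arg q|\le\alpha<\pi$. By Mergelyan's theorem, $\sqrt q$ and $(\sqrt q+t)^{-1}$, for $t>0$, are uniform limits of polynomials on $X$.

Since $\operatorname{Re}\sqrt q\ge0$, we have $|m/(\sqrt q+t)^2|\le1$ on $X$. Extending the functional calculus by continuity, (12) gives
$$\|m(S,P)x\|\le\|(\sqrt q+t)^2(S,P)x\|.$$
Letting $t\to0$ and using (14) proves (13).

**Step 2: $X$ is polynomially convex.** A point $(s,p)$ of the polynomial hull satisfies (12), and hence (13). If $|p|<1$, then $\beta=(s-\bar sp)/(1-|p|^2)$ lies in $K$, and $s=\beta+\bar\beta p$. If $|p|=1$, a representing probability measure for the point is carried by the fibre of $X$ over $p$. That fibre is convex, so it contains $(s,p)$.

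By the Oka–Weil theorem, it remains to extend (12) to matrix polynomials $G$.

**Step 3: the shift part.** Let $D=(1-P^*P)^{1/2}$. By (13),
$$\langle(S-S^*P)x,x\rangle\in\|Dx\|^2K .$$
Since $K$ is bounded, polarization gives a bounded operator $F$ on $\overline{\operatorname{ran}}\,D$ with $S-S^*P=DFD$. Its numerical range lies in $K$. Moreover,
$$D(FD+F^*DP)=S-S^*P+(S^*-P^*S)P=D^2S,$$
so $DS=FD+F^*DP$.

Put $Jx=(DP^jx)_{j\ge0}$, and let $B$ be the backward shift on $\ell^2(\overline{\operatorname{ran}}\,D)$. Then
$$JP=BJ,\qquad JS=(F+F^*B)J,\qquad\|x\|^2=\|Jx\|^2+\lim_j\|P^jx\|^2.\tag{15}$$
For $|p|=1$, the operator $F+pF^*$ is a scalar multiple of a selfadjoint operator. Its spectrum lies in the closure of its numerical range, and hence in $\{\beta+\bar\beta p:\beta\in K\}$. Bounding a Toeplitz operator by its symbol gives
$$\|G(F+F^*B,B)\|\le\sup_{|p|=1}\|G(F+pF^*,p)\|\le\|G\|_X.\tag{16}$$

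**Step 4: the remaining part.** Let $H_\infty$ be the Hilbert space obtained from the semi-inner product $\lim_j\langle P^jx,P^jy\rangle$. The pair $(S,P)$ induces a pair $(S_\infty,P_\infty)$ on it that satisfies (12), and $P_\infty$ is an isometry. Since $DP^jx\to0$, the identity $S-S^*P=DFD$ gives $S_\infty=S_\infty^*P_\infty$.

Let $V$ be the minimal unitary extension of $P_\infty$. Every operator $A$ commuting with $P_\infty$ extends, with the same norm, by $V^{-j}x\mapsto V^{-j}Ax$. The extension $N$ of $S_\infty$ commutes with $V$ and satisfies $N=N^*V$, so $N$ is normal. The pair $(N,V)$ satisfies (12). By Step 2, its joint spectrum lies in $X$.

The spectral theorem now gives $\|G(S_\infty,P_\infty)\|\le\|G\|_X$. Together with (15) and (16), this proves $\|G(S,P)\|\le\|G\|_X$. So rational dilation holds on $X$.

**Step 5: inequivalence.** For an interior point $x$ of $X$ and $v\in\mathbb C^2$, put
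$$c_x(v)=\sup\{|df_x(v)|:f\in R(X),\ \|f\|_X\le1,\ f(x)=0\}.$$
By (2), $c_x(v)\le1$ exactly when $X$ is a spectral set for the $2\times2$ Parrott pair at $x$ with $B(f)=df_x(v)$.

For this pair, that condition is equivalent to (13). Indeed, (13) implies $\|P\|\le1$ because $0$ lies in the convex hull of $I$. Since $P^j\to0$, Step 3 alone then gives the spectral inequality. Writing $\Psi_\omega=(2\omega p-s)/(2-\omega s)$, we conclude from (14) and (1) that
$$c_x(v)=\max_{\omega\in I}\frac{|(d\Psi_\omega)_x(v)|}{1-|\Psi_\omega(x)|^2},\qquad c_0(v)=\max_{\omega\in I}\bigl|\omega v_2-\tfrac12v_1\bigr| .$$

The functionals in the second formula are pairwise nonproportional and have equal Euclidean length. Each is therefore an extreme point of the dual unit ball of $c_0$. So, for finite $I$, the cardinality of $I$ is the least number $l$ such that every $c_x$ is a maximum of $l$ moduli of linear functionals. For the bidisc this number is $2$. For the symmetrized bidisc no finite number suffices.

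An isomorphism between two of these uniform algebras is induced by a homeomorphism of the underlying polynomially convex sets. By invariance of domain, it maps interior onto interior. It is biholomorphic there and preserves the norms $c_x$. Hence it preserves $l$, which completes the proof. ∎

## References

1. J. Agler, *Rational dilation on an annulus*, Ann. of Math. 121 (1985).
2. J. Agler, J. Harland, B. Raphael, *Classical function theory, operator dilation theory, and machine computation on multiply-connected domains*, Mem. Amer. Math. Soc. 191 (2008).
3. J. Agler, N. J. Young, *A commutant lifting theorem for a domain in $\mathbb C^2$ and spectral interpolation*, J. Funct. Anal. 161 (1999).
4. T. Andô, *On a pair of commutative contractions*, Acta Sci. Math. (Szeged) 24 (1963).
5. W. Arveson, *Subalgebras of $C^*$-algebras II*, Acta Math. 128 (1972).
6. J. A. Ball, H. Sau, *Rational dilation of tetrablock contractions revisited*, arXiv:1907.10832.
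7. S. R. Bell, *The Cauchy Transform, Potential Theory and Conformal Mapping*, 2nd ed., CRC Press, 2016.
8. T. Bhattacharyya, S. Pal, S. Shyam Roy, *Dilations of $\Gamma$-contractions by solving operator equations*, Adv. Math. 230 (2012).
9. M. Dritschel, S. McCullough, *The failure of rational dilation on a triply connected domain*, J. Amer. Math. Soc. 18 (2005).
10. S. Mandal, S. K. Ray, *Failure of rational dilation on the tetrablock via Parrott homomorphisms*, arXiv:2609.37698.
11. S. Pal, *The failure of rational dilation on the tetrablock*, arXiv:1405.4985.
12. S. Pal, N. Tomar, *Operators associated with the pentablock and their relations with biball and symmetrized bidisc*, arXiv:2309.15080.
13. S. Pal, N. Tomar, *On rational dilation on two domains associated with the $\mu$-synthesis*, arXiv:2612.14194.
14. S. Parrott, *Unitary dilations for commuting contractions*, Pacific J. Math. 34 (1970).
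15. V. Paulsen, *Representations of function algebras, abstract operator spaces, and Banach space geometry*, J. Funct. Anal. 109 (1992).
16. J. Pickering, *Counterexamples to rational dilation on symmetric multiply connected domains*, Complex Anal. Oper. Theory 4 (2010).
17. G. Pisier, *Introduction to Operator Space Theory*, Cambridge University Press, 2003.
18. B. Sz.-Nagy, *Sur les contractions de l'espace de Hilbert*, Acta Sci. Math. (Szeged) 15 (1953).
19. B. Sz.-Nagy, C. Foias, *Harmonic Analysis of Operators on Hilbert Space*, North-Holland, 1970.
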